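\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=28mm]{geometry}
\newtheorem{theorem}{Theorem}
\newtheorem*{assumption}{Assumption}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\N}{\mathbb N}
\newcommand{\T}{\mathbb T}
\newcommand{\Pb}{\mathbb P}
\newcommand{\eps}{\varepsilon}
\newcommand{\vp}{\varphi}
\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cG}{\mathcal G}
\newcommand{\cN}{\mathcal N}
\newcommand{\cR}{\mathcal R}
\newcommand{\cT}{\mathcal T}
\newcommand{\cU}{\mathcal U}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\pq}{\preccurlyeq}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\Id}{\mathrm{Id}}
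\newcommand{\env}{\mathrm{env}}

\begin{document}
\title[Typical solutions of gKdV are almost periodic]{Typical small solutions of generalized Korteweg--de Vries equations are almost periodic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the generalized Korteweg--de Vries equation on the circle, with no external parameter and with an analytic nonlinearity whose cubic term is non-degenerate. We draw a small initial datum at random, with Fourier coefficients of size $\eps k^{-s}$, where $s$ exceeds an absolute constant. With probability tending to one as $\eps\to0$, the solution is global and almost periodic in time, and the modulus of each Fourier coefficient keeps its initial value for all times, up to a relative error $\eps^{3/4}$. For such data, stability was known only for times $\eps^{-r}$ and in regularity $s\gtrsim r^2$. The proof is a KAM iteration in which near resonant terms are kept in the perturbation and estimated on average, in an $\ell^p$ quasi-norm with $p<1$.
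\end{abstract}
\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Small solutions of resonant Hamiltonian PDEs on the circle have been studied in two ways. The first describes most solutions, for a finite time. Using the initial datum to modulate the frequencies, Bourgain \cite{Bou00} and Bernier, Faou and Gr\'ebert \cite{BFG20} proved that most small smooth solutions of the nonlinear Schr\"odinger equation (NLS) are stable for times $\eps^{-r}$; see \cite{LX23,BC24} for further developments. Bernier and Gr\'ebert \cite{BG21} obtained such a theorem for the generalized Korteweg--de Vries and Benjamin--Ono equations. They need a Sobolev index $s\gtrsim r^2$, so that a given regularity yields only one polynomial time scale.

The second way describes special solutions, for all times. Finite dimensional invariant tori were constructed in \cite{KP96,KP03}, among many other works. For NLS with a random convolution potential, Bourgain \cite{Bou05} constructed full dimensional tori in Gevrey regularity, and Biasco, Corsi, Gentile and Procesi \cite{BCGP24} showed that almost periodic Gevrey solutions have asymptotically full measure. Without external parameters, infinite dimensional tori were found by Bernier, Gr\'ebert and Robert \cite{BGR24} and full dimensional ones by Bernier and Procesi \cite{BP26}, both for NLS. Wu and Yuan \cite{WY26} obtained infinite dimensional tori on sparse sets of modes for a perturbed modified KdV equation, and Huang \cite{Hua26} considers generalized Benjamin--Ono equations. The amplitudes of the tori of \cite{BP26} decay super-exponentially, and that paper records as open the problem of preserving the actions of random data for all times. Polynomial decay is a separate difficulty, raised in \cite[Problem 7.1]{Kuk04}. Even with a potential, the known full dimensional tori decay faster than any power \cite{Con24}, the Sobolev tori of \cite{BMP23} are sparse, and Tong and Li \cite{TL26} have exhibited Diophantine potentials for which polynomially decaying tori do not persist.

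In this paper we treat both problems for the equation
\begin{equation}\tag{gKdV}\label{gKdV}
\partial_tu=\partial_x(-\partial_x^2u+f(u)),\qquad x\in\T=\R/\Z,\qquad\int_\T u\,dx=0,
\end{equation}
where $f(y)=\sum_{d\ge2}f_dy^d$ is real analytic near the origin. We write $u_k=\int_\T ue^{-2i\pi kx}dx$, and we give $\T^\infty=(\R/2\pi\Z)^{\N^*}$ the product topology.

\begin{assumption}
The quadratic and cubic coefficients of $f$ satisfy
\begin{equation}\tag{A}\label{A}
f_3\ne0\qquad\text{and}\qquad18\pi^2k^2f_3+f_2^2\neq0\quad\text{for all }k\in\N^*.
\end{equation}
\end{assumption}

\begin{theorem}\label{main}
There is an absolute constant $s_0$ such that, for each $s\ge s_0$, there is $c>0$ with the following property. Assume \eqref{A}. Let $(\alpha_k)_{k\ge1}$ be arbitrary real numbers. Let $(X_k)_{k\ge1}$ be independent nonnegative random variables such that $X_k^2$ has a density bounded by $C_0$ and $\mathbb EX_k^{16}\le C_0$. Set
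\[
u^0(x)=2\eps\sum_{k\ge1}k^{-s}X_k\cos(2\pi kx+\alpha_k).
\]
If $\eps\le\eps_*(f,s,C_0)$ then, with probability at least $1-\eps^c$, the solution of \eqref{gKdV} with datum $u^0$ is global and
\begin{equation}\label{form}
u(t,x)=V(\omega t)\big(x+vt+Y(\omega t)\big),\qquad t\in\R.
\end{equation}
Here $V:\T^\infty\to H^{s-1}$ and $Y:\T^\infty\to\R$ are continuous, $v\in\R$, the frequencies $(\omega_k)_{k\ge1}$ are rationally independent, and for all $k\ge1$ and $\vartheta\in\T^\infty$
\begin{gather}
|V(\vartheta)_k-e^{i\vartheta_k}u^0_k|\le\eps^{3/4}|u_k^0|,\label{close}\\
\Big|\omega_k-(2\pi k)^3+\Big(6\pi kf_3+\frac{f_2^2}{3\pi k}\Big)|u_k^0|^2\Big|\le k\eps^{5/2}.\label{freq}
\end{gather}
The shift $vt+Y(\omega t)$ equals $\int_0^t\int_\T f'(u)\,dx\,dt'$. In particular $u$ is almost periodic with values in $H^{s-1}$, and
\begin{equation}\label{actions}
\big||u_k(t)|-|u_k^0|\big|\le\eps^{3/4}|u^0_k|\qquad\text{for all }t\in\R\text{ and all }k.
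\end{equation}
\end{theorem}

Thus, under \eqref{A}, the time $\eps^{-r}$ of \cite{BG21} becomes infinite, and the regularity threshold becomes an absolute constant. To our knowledge, this is the first proof that typical small solutions of a non-integrable Hamiltonian PDE without external parameters are almost periodic. The theorem does not cover all the equations of \cite{BG21}: see Section \ref{comments}.

\section{Strategy of proof and overview of difficulties}

We build a sequence of normal forms adapted to the initial datum. At step $n$, the modes of amplitude larger than a threshold $\eps_n$ are in action--angle variables, and the perturbation has size $\eps_n^{2.05}$ or less. Opening the modes successively is an idea of P\"oschel \cite{Pos02}, carried out with internal parameters in \cite{BGR24,BP26,WY26}. Here the thresholds follow the decay of the datum, and there is a single KAM step between two openings. Removing terms in the order of the size of their largest amplitude, around a torus that depends on the datum, goes back to \cite{Bou00,BC24}.

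\subsection{Overview of difficulties}
\subsubsection{Polynomial decay}
A Diophantine condition in infinite dimension costs a fixed power of every mode of a monomial at every step. Polynomial decay can pay for only finitely many steps. We therefore do not ask all the relevant divisors to be large. We measure the perturbation by the $\ell^p$ quasi-norm of its Fourier coefficients, with $p=1/100$, and we keep the terms whose divisor is too small. If each divisor is too small with conditional probability $\beta$, these terms carry on average a fraction $\beta$ of the $p$-th power of the norm. Their norm thus gains about $\beta^{100}$, however many they are. This is close in spirit to the fractional moment method \cite{AM93}. Fractional moments of divisors also appear, for one normal form step, in \cite{TL26}.

\subsubsection{The unbounded nonlinearity}
We remove the loss of derivative by a gauge transform and a Poincar\'e normal form. This combination and the underlying resonance inequalities are known from work on nonlinear smoothing, notably by Oh and Stefanov \cite{OS20}; see also \cite[Section 3]{BG21}. Our changes of variables are not symplectic. We use instead the reversibility of \eqref{gKdV} under $(t,x)\mapsto(-t,-x)$.

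\subsubsection{The twist}
As stressed in \cite{BGR24,BP26}, the amplitude--frequency map must be controlled uniformly in the dimension, and \cite{BP26} reduces this to the boundedness of a kernel of Hilbert type. We show that, for $j\neq k$, the derivative of the $k$-th frequency with respect to the $j$-th action is a small multiple of $\min(1,j/k)$. This bound is built into weights for which stability under composition is automatic.

\subsection{Comments on Theorem \ref{main}}\label{comments}
\begin{itemize}
\item The theorem applies to the laws used in \cite{BG21}, where $\alpha_k=0$ and the actions are uniformly distributed. After conditioning on the phases, it applies to Gaussian data.
\item By \eqref{actions}, every finite Sobolev norm of $u^0$ is preserved for all times up to a factor $1\pm\eps^{3/4}$.
\item We do not treat the generalized Benjamin--Ono equation, nor the case $f_3=0\neq f_2$. For these, the finite time result of \cite{BG21} is not improved. Our set of data is not claimed to be open, and we do not optimize $s_0$, which is very large, or $c$.
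\item In the notation of \cite{BG21}, $f_2=3a_3$ and $f_3=4a_4$, so the second condition in \eqref{A} reads $8\pi^2k^2a_4+a_3^2\ne0$. Like the assumption made there, it says that no diagonal coefficient of the quartic normal form vanishes. The arXiv version of \cite{BG21} prints $4\pi^2$ in place of $8\pi^2$. We recompute this constant below; for $f(y)=3y^2$, \eqref{freq} agrees with \cite{KP03}.
\end{itemize}

\subsection{Outline of the work}
Section \ref{sec:reg} regularizes the equation. Section \ref{sec:class} introduces the vector fields of the iteration. Section \ref{sec:sd} estimates the probability that one divisor is small. Section \ref{sec:kam} contains the iteration step, and Section \ref{sec:dyn} proves Theorem \ref{main}.

\subsection{Notations}
We set $\la a\ra=\max(1,|a|)$ and write $\ell^1_6$ for the space of sequences with $\sum_{a\in\Z^*}|a|^6|u_a|<\infty$. The variables $u_k$ and $u_{-k}$ are independent, $u$ is \emph{real} if $u_{-k}=\overline{u_k}$, and $I_k=u_ku_{-k}$. The norm $|\ell|$ of an integer vector is its $\ell^1$ norm. The constants in $\lesssim$ may depend on $f,s,C_0$, but not on $\eps$ or $n$.

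We rescale time by $(2\pi)^3$ and put $c_d=f_d/(4\pi^2)$. For a series
\[
F(u)_q=\sum_{d\ge2}\ \sum_{a_1+\dots+a_d=q}F(q;a)\,u_{a_1}\cdots u_{a_d}
\]
the coefficients are symmetric in the \emph{inputs} $a=(a_1,\dots,a_d)\in(\Z^*)^d$. The \emph{output} $q=0$ is used for scalar functions. We write $\nu_1\ge\nu_2\ge\cdots$ for the moduli of the inputs, with $\nu_i=1$ if $i>d$, and
\[
\mu=\max(|q|,\nu_1),\qquad\Omega(q;a)=q^3-a_1^3-\dots-a_d^3,\qquad(\Lambda u)_q=q^3u_q.
\]
The \emph{gauged system} is
\begin{equation}\label{gauged}
\dot u=i\Lambda u+iN(u),\qquad\dot\vp_0=\sum_ddc_d\int_\T u^{d-1}dx,\qquad N(q;a)=c_d\,q\,\big(1-\#\{i:a_i=q\}\big).
\end{equation}
If $(\vp_0,u)$ solves \eqref{gauged}, then $(e^{iq\vp_0}u_q)_q$ solves the rescaled \eqref{gKdV}. The \emph{reflection} is the map $(\vp_0,(u_a)_a)\mapsto(-\vp_0,(u_{-a})_a)$. It reverses the sign of the vector field \eqref{gauged}, and fields with this property are called \emph{reversible}.

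\section{The regularizing normal form}\label{sec:reg}

In this section only, the constants in $\lesssim$ may grow like $C^{d+1}$ with the degree $d$. We first define the weights used throughout the paper. They bound the first three derivatives of a vector field in the directions of the modes $k$, $j$ and $-j$.

\begin{definition}[Weights]\label{def:w}
For $k\in\Z^*$ and $j\in\N^*$, set $(k_1,k_2,k_3)=(k,j,-j)$ and
\[
b_{kj}=\min(1,j/|k|)\ \text{ if }j\ne|k|,\qquad b_{kj}=|k|\ \text{ if }j=|k|.
\]
Let $\Theta:\Z\to[1,\infty)$ satisfy $\Theta(0)=1$. For $S\subset\{1,2,3\}$ and $a\in\Z$, set $e_\emptyset(a)=\la a\ra^{-6}\Theta(a)^{-3}$, $e_S(a)=1$ if $\#S=2$, and
\[
e_{\{i\}}(a)=\begin{cases}1&a=k_i,\\ \la a-k_i\ra^{-2}|k_i|^{-1}\Theta(a)^{-1}&a\ne k_i,\end{cases}
\qquad
e_{\{1,2,3\}}(a)=\begin{cases}b_{kj}&a=k,\\ b_{kj}|k|\Theta(a)&a\neq k.\end{cases}
\]
A \emph{labelling} of $(a_1,\dots,a_d)$ appends finitely many fictitious entries equal to $0$, and gives all the entries pairwise disjoint labels $S_i\subset\{1,2,3\}$. An entry is \emph{unlabelled} if $S_i=\emptyset$. The value of the labelling at $q\in\Z$ is $\prod_ie_{S_i}(a_i)/e_{\cup S_i}(q)$. The weight $w_{K,\Theta}(q;a)$ is the supremum of these values over all labellings and all $|k|,j>K$. We write $w_0=w_{0,1}$.
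\end{definition}

Giving an intermediate index $q'$ the union of the labels of $a'$, we get
\begin{equation}\label{submult}
w(q;a,a')\le w(q;a,q')\,w(q';a'),\qquad w(q;a,0)=w(q;a).
\end{equation}
Let $\cA$ be the class of series with real coefficients such that $|F(q;a)|w_0(q;a)\lesssim1$. The empty labelling shows that they converge near $0$ in $\ell^1_6$. By \eqref{submult} and the method of majorants, if $F,F'\in\cA$ then $dF\cdot F'$, $F\circ(\Id+F')$ and $(\Id+F)^{-1}-\Id$ belong to $\cA$.

\begin{proposition}[Regularizing normal form]\label{prop:reg}
There is a map $\Phi_0\in\Id+\cA$, preserving reality and commuting with the reflection, which pulls \eqref{gauged} back to
\[
\dot u_{\pm k}=\pm i(k^3+T_k^0I_k)u_{\pm k}+(P_0)_{\pm k},\qquad\dot\vp_0=6c_3\sum_{j\ge1}I_j+(P_0)_0,\qquad T^0_k=-3c_3k-\frac{2c_2^2}{3k}.
\]
The series $(-i(P_0)_q)_{q\neq0}$ and $(P_0)_0$ belong to $\cA$ and vanish at the origin to order $4$ and $3$ respectively.
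\end{proposition}

Assumption \eqref{A} means exactly that $|T_k^0|\gtrsim k$.

\subsection{Two preparatory lemmas}

\begin{lemma}\label{lem:GH}
Let $q=a_1+\dots+a_d$, with $d\ge0$, and let $F$ be a number satisfying one of the following conditions.
\begin{itemize}
\item[(G)] $|F|\lesssim\min(1,\nu_2\nu_4/\la q\ra)$.
\item[(H)] $q\neq0$, $|F|\lesssim|q|\min(1,\nu_2^2\nu_4/q^2)$, $|q|\lesssim\nu_3^{3/2}$, and $q$ does not occur exactly once among the inputs.
\end{itemize}
Then $|F|w_0(q;a)\lesssim1$.
\end{lemma}

\begin{proof}
Fix $k,j$ and a labelling, and let $W$ be the product of the moduli of the unlabelled inputs. These contribute $W^{-6}$ to the value. The sum of the labelled entries is within $dW$ of $q$, and $\nu_4\le W$. Put $b=b_{kj}$, so that $b|k|\ge\min(|k|,j)\geq1$.

\smallskip\noindent$\bullet$ \emph{No labelled entry.} We need $|F|\la q\ra^6\lesssim W^6$. This follows from $\la q\ra\lesssim\nu_1$, $|F|\lesssim\nu_3^{3/2}$ and $W\ge\nu_1\nu_3$.

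\smallskip\noindent$\bullet$ \emph{One labelled entry $x$.} Here $\nu_2\le W$, so $|F|\lesssim W^3/\la q\ra$. Since $|q-x|\le dW$, the definition gives $e_S(x)/e_S(q)\lesssim\la q\ra W^3$ for every $S\neq\emptyset$.

\smallskip\noindent$\bullet$ \emph{Two labelled entries.} Here $\nu_3\le W$, so $|F|\lesssim W^{3/2}$, and both labelled entries have $e_S\le1$. This is enough unless the union of the labels is $\{1,2,3\}$, $q=k$ and $j<|k|$. In that case one entry $x$ has a label $\{i\}$, and we need $|F|e_{\{i\}}(x)\lesssim W^6j/|k|$. Under (H), $|k|\lesssim W^{3/2}$, so $|F|\lesssim W^3/|k|$. Under (G), there are three possibilities. If $i=1$ and $x\ne k$, then $e_{\{1\}}(x)\le1/|k|$. If $i=1$ and $x=k$, the other labelled entry has modulus at most $dW$, so $|F|\lesssim W^2/|k|$. If $i\ne1$, then $|F|\lesssim W^2\la x\ra/|k|$ and $\la x\ra e_{\{i\}}(x)\le2j$.

\smallskip\noindent$\bullet$ \emph{Three labelled entries $x_1,x_2,x_3$.} Let $x_i$ have the label $\{i\}$ and put $O=\prod_i\la x_i-k_i\ra$. These entries contribute $O^{-2}$, times $|k_i|^{-1}$ for each $i$ such that $x_i\neq k_i$. Moreover $\nu_2\lesssim jOW$ and $|q|\lesssim|k|OW$.

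If $q\ne k$, we use $|F|\lesssim\min(\la q\ra,W\nu_2)\lesssim W^2O\min(|k|,j)$. Let $q=k$. Under (G), $|F|\lesssim W^2O\min(1,j/|k|)$. Under (H), the same bound holds for $|F|/|k|$, which settles the case $x_1\neq k$. If $x_2\ne j$ or $x_3\ne-j$, we use
\[
|F|/j\lesssim W^3O^2\min(|k|/j,j/|k|)\le W^3O^2b.
\]
Finally let $x_i=k_i$ for all $i$. If $j=|k|$, then $|F|\lesssim|k|=b$. Otherwise (H) forces an unlabelled input to equal $k$, so $|F|\lesssim|k|\le W^2/|k|$.
\end{proof}

\begin{lemma}\label{lem:arith}
\emph{(i)} If no two nonzero integers among $x_1,x_2,x_3$ are opposite, then
\[
|x_1^3+x_2^3+x_3^3|\ge\tfrac12\max_ix_i^2-18|x_1+x_2+x_3|^3.
\]
\emph{(ii)} Let $q=a_1+\dots+a_d$, $|a_1|=\nu_1$, $\beta=q-a_1\ne0$ and $100d^2\nu_2^2\nu_4\le q^2$. Then
\[
|\Omega(q;a)|\ge\mu^2\qquad\text{and}\qquad\Big|\frac{qa_1}{\Omega(q;a)}-\frac1{3\beta}\Big|\lesssim\frac{\nu_2^2\nu_4}{q^2}.
\]
\end{lemma}

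\begin{proof}
(i) Let $y=-x_1-x_2-x_3$ and $X=\max|x_i|$. We may assume $X\ge6|y|$ and $X>0$. We have
\begin{equation}\label{cubes}
x_1^3+x_2^3+x_3^3+y^3=3(y+x_1)(y+x_2)(y+x_3).
\end{equation}
The three factors are nonzero integers. One has modulus at least $5X/6$, and another at least $X/4$. This gives (i).

(ii) We have $\Omega=3\beta qa_1+\beta^3-\sum_{i\ge2}a_i^3$. Order the inputs by decreasing modulus. Since $|a_2+a_3|\le2d|\beta|\nu_4$ and $|\beta|\le d\nu_2$, we get $|\beta^3-\sum_{i\ge2}a_i^3|\le8d^2|\beta|\nu_2^2\nu_4$. As $|\beta|\le|q|/10$, both claims follow.
\end{proof}

Identity \eqref{cubes} also shows the following classical fact. If $m\neq0$ is an integer vector with $|m|\le4$ and $\sum km_k=0$, then
\begin{equation}\label{no4}
\textstyle\sum k^3m_k\ne0.
\end{equation}

\subsection{Proof of Proposition \ref{prop:reg}}
For a series $F$, let $F^{\rm nr}$ be its part with $|\Omega|\ge\mu^2/4$, and let $F^{\rm r}=F-F^{\rm nr}$. All quadratic terms belong to the first part. Set
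\[
B_1=N^{\rm nr}/\Omega,\qquad N'=dB_1\cdot N,\qquad B_2=N'^{\,\rm nr}/\Omega,\qquad B=B_1+B_2.
\]
If $u$ solves \eqref{gauged}, then $v=u+B(u)$ solves
\begin{equation}\label{poincare}
\dot v=i\Lambda v+i(N-\Omega B+dB\cdot N)(u)=i\Lambda v+i(N^{\rm r}+N'^{\,\rm r}+dB_2\cdot N)(u).
\end{equation}

\noindent$\bullet$ \emph{Step 1: the easy terms.} We have $|N|\lesssim|q|$, hence $|B_1|\lesssim|q|/\mu^2$, $|N'|\lesssim1$, $|B_2|\lesssim\mu^{-2}$ and $|dB_2\cdot N|\lesssim1/|q|$. So $B$ and $dB_2\cdot N$ satisfy (G), as does the right side of the equation for $\vp_0$.

\smallskip\noindent$\bullet$ \emph{Step 2: $N^{\rm r}$ satisfies} (H). Suppose $N^{\rm r}(q;a)\ne0$, and order the inputs by decreasing modulus. By \eqref{gauged}, $q$ does not occur exactly once among them. Lemma \ref{lem:arith}(ii) then gives $q^2<100d^2\nu_2^2\nu_4$. It remains to see that $|q|\lesssim\nu_3^{3/2}$. If $a_1+a_2=0$, or if $q$ occurs twice, then $|q|\le d\nu_3$. Otherwise Lemma \ref{lem:arith}(i), applied to $(-q,a_1,a_2)$, gives $\mu^2/4>\mu^2/2-19d^3\nu_3^3$.

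\smallskip\noindent$\bullet$ \emph{Step 3: $N'^{\,\rm r}$ satisfies} (G). Since $|N'|\lesssim1$, we may assume $100d^2\nu_2^2\nu_4\le q^2$. By Lemma \ref{lem:arith}(ii), the largest input is $q$. The other inputs, and all their partial sums, have modulus at most $|q|/10$.

In $dB_1\cdot N$, the input $q$ cannot enter $B_1$ directly, since it would occur there exactly once. So $N'(q;a)$ is an average of sums of terms
\[
d'd''B_1(q;q-\beta,a')\,N(q-\beta;q,a''),\qquad\beta=\textstyle\sum a'_i=-\sum a''_i,
\]
where $(a',a'')$ splits the other inputs into two nonempty parts, of lengths $d'-1$ and $d''-1$. Such a term vanishes if $\beta=0$. Otherwise, by Lemma \ref{lem:arith}(ii), it equals
\[
d'd''c_{d'}c_{d''}\frac{q(q-\beta)}{\Omega(q;q-\beta,a')}=d'd''c_{d'}c_{d''}\Big(\frac1{3\beta}+O\Big(\frac{\nu_2^2\nu_4}{q^2}\Big)\Big).
\]
Exchanging $a'$ and $a''$ changes $\beta$ into $-\beta$, so the main terms cancel. This proves (G).

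\smallskip\noindent$\bullet$ \emph{Step 4: the cubic terms.} By Lemma \ref{lem:GH}, equation \eqref{poincare} reads $\dot v=i\Lambda v+iF(v)$ with $F\in\cA$ vanishing to order $3$. Let $B_3\in\cA$ be the cubic part of $F$ with $\Omega\neq0$, divided by $\Omega$. In the variable $v+B_3(v)$, the series $F$ is replaced by $(F-\Omega B_3+dB_3\cdot F)\circ(\Id+B_3)^{-1}\in\cA$. We take $\Phi_0=(\Id+B)^{-1}\circ(\Id+B_3)^{-1}$. Its coefficients are real and invariant under $(q;a)\mapsto(-q;-a)$, which gives the symmetries.

By \eqref{no4}, the remaining cubic terms are the monomials $u_qu_ju_{-j}$ of $N+N'$. In $N$ they sum to $-3c_3qu_q^2u_{-q}$. The cubic part of $N'$ is
\[
\frac{2c_2^2}3\sum_{a\ne q}\frac{u_a}a\,(u^2)_{q-a}.
\]
For $|j|\ne|q|$ the contributions of $a=j$ and $a=-j$ cancel, and $a=-q$ gives $-\frac{2c_2^2}{3q}u_q^2u_{-q}$. Finally, $\dot\vp_0=3c_3\int u^2+O(u^3)$ because $u$ has zero mean. \qed

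\section{The vector fields and their properties}\label{sec:class}

\subsection{Scales}
Let $\eta>0$ be a small absolute constant. We set $\tau=5/\eta$, $s'=s-1/8$, $\gamma=\eps^{\eta/(2s)}$ and
\begin{gather*}
\eps_0=\eps/\gamma,\quad\eps_{n+1}=\eps_n^{1.001},\quad A_a=\eps_0|a|^{-s'},\quad K_n=\#\{k\ge1:A_k>\eps_n\},\\
\Gamma_n=\eps_n/\eps_{n+1}=\eps_n^{-1/1000},\quad M_n=\eps_n^{-\eta},\quad\rho_n=\eps_n^2/M_n,\quad R_n=\eps_nM_n,\\
L_n=2\cdot4^n\log(1/\eps_n),\quad\Delta_n=\eps_n^2\Gamma_n^{-1.9},\quad E_n=\eps_0^{4/5}\eps_n^{2.05},\quad\delta_n=\eps_0^{4/5}\eps_n^{1/40},\\
\Theta_n(a)=\min\big((\eps_0/\eps_n)^{1/10},\la a\ra^{1/\eta}\big),\quad w_n=w_{K_n,\Theta_n}.
\end{gather*}
Note that $K_0=0$ and $\Theta_0=1$. We drop the index $n$ from $\Gamma,M,L,\Delta$.

We write $x\pq y$ if $x\le M^Cy$, where $C$ is an absolute constant, \emph{independent of $\eta$ and $s$}. Finitely many such constants occur. We first fix $\eta$ so that $M^C\le\Gamma^{1/100}$ for all of them. Since $K_{n+1}\le\eps_{n+1}^{-1/s'}$, we can next fix $s_0$, and then $\eps_*$, so that for all $n$
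\begin{equation}\label{hier}
(K_{n+1}+2)^{10\tau}\gamma^{-10}+(C'L)^{2s}+(2n+1)^n\le M^{1/1000},\qquad\gamma^{-s}\le M.
\end{equation}
Here $C'$ is any of the constants implicit in $\lesssim$. In particular, powers of $K_{n+1}$ up to $10\tau$ are $\pq1$. For every $c>0$, the sum $\sum_n\eps_n^c$ tends to $0$ with $\eps$.

\subsection{Coordinates and norms}
Write $K=K_n$, $\rho=\rho_n$, $R=R_n$. \emph{Centres} of level $n$ are numbers $(\xi_k)_{1\le k\le K}$ such that
\begin{equation}\label{centres}
M^{-1/4}A_k^2\le\xi_k\le2A_k^2.
\end{equation}
They satisfy $\xi_k\ge M^{3/4}\rho$. They define coordinates $(\vp_0,\vp,y,z)$ by
\[
u_{\pm k}=(\xi_k+y_k)^{1/2}e^{\pm i\vp_k}\quad(1\le k\le K),\qquad u_a=z_a\quad(|a|>K).
\]
A point $x$ is identified with its Cartesian coordinates, which we denote by $x_a$. For $1\le\lambda\le2$, put $\varsigma_{n,\lambda}=1+\lambda4^{-n}$ and
\[
D_{n,\lambda}=\Big\{|\operatorname{Im}\vp_k|<\varsigma_{n,\lambda},\ |y_k|<\lambda\rho,\ \sum_{|a|>K}|z_a|/e_\emptyset(a)<\lambda R\Big\},\qquad D_n=D_{n,1}.
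\]
A vector field is a sum of \emph{terms}
\[
F(y)\,e^{i\ell\cdot\vp}z_{a_1}\cdots z_{a_d}\,\partial_\star,\qquad\ell\in\Z^K,\quad d\ge0,\quad\star\in\{\vp_0,\vp_k,y_k,z_q\},
\]
with holomorphic coefficients $F$, symmetric in $a$. Nothing depends on $\vp_0$. The output of the term is $q$ if $\star=z_q$, and $0$ otherwise. Its \emph{legs} are its inputs, together with its output if that is nonzero.

The rotations $\cR_\vartheta:u_{\pm k}\mapsto e^{\pm i\vartheta_k}u_{\pm k}$ multiply a term by $e^{im\cdot\vartheta}$, where the integer vector $m=(m_k)_{k\ge1}$ is called its \emph{harmonic}. The harmonic does not depend on the coordinates, and its restriction to $[1,K]$ is $\ell$. All our fields are translation invariant: $\sum km_k=0$.

The \emph{size} of a term is
\[
\sup_{|y|_\infty<\lambda\rho}|F(y)|\,(\lambda R)^d\,w_n(q;a)/\mathsf s_\star,\qquad\text{where }\mathsf s_\star=1,\rho,R\text{ for }\star\text{ of type }\vp,y,z.
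\]
Let $\|X_\ell\|_{n,\lambda}$ be the sum over $d$ of the supremum of the sizes of the terms of $X$ with index $\ell$ and degree $d$. With $p=1/100$, we set
\[
\|X\|_{n,\lambda}^p=\sum_{\ell\in\Z^K}\big(e^{\varsigma_{n,\lambda}|\ell|}\|X_\ell\|_{n,\lambda}\big)^p.
\]
This quantity is subadditive, and it decreases when terms are deleted. For given $\ell$, the inputs determine the output $q$. So the empty labelling shows that $X$ is holomorphic on $D_{n,\lambda}$, where its components are bounded by $\mathsf s_\star\|X\|_{n,\lambda}$; the $z$ component is measured in the norm $\sum|z_a|/e_\emptyset(a)$.

For $k>K$ we write $\partial_{\vp_k}=i(z_k\partial_{z_k}-z_{-k}\partial_{z_{-k}})$. A \emph{normal form} is a field
\[
\cN=\sum_{k\ge0}\omega_k(I)\partial_{\vp_k},\qquad\omega_k(I)=\omega_k(0)+\sum_{j\ge1}T_{kj}I_j,
\]
with real coefficients. We put $b_{0j}=1$, and $\xi_j=0$ for $j>K$.

\subsection{Brackets and flows}
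We write $\ad_XX'=[X,X']=dX'\cdot X-dX\cdot X'$.

\begin{lemma}\label{lem:bracket}
If $1\le\lambda'<\lambda\le2$, then $\|[X,X']\|_{n,\lambda'}\pq(\lambda-\lambda')^{-1}\|X\|_{n,\lambda}\|X'\|_{n,\lambda}$.
\end{lemma}

\begin{proof}
Consider $dX'\cdot X$. By \eqref{submult}, the weight of a product of two terms is at most the product of their weights. A derivative in $z$ costs a factor $d$, and the intermediate index is determined by translation invariance. A derivative in $\vp$ costs $|\ell|$. A derivative in $y$ costs $K/(\lambda-\lambda')$, by Cauchy's estimate. Decreasing $\lambda$ to $\lambda'$ absorbs $d$ and $|\ell|$ at the cost $C4^n/(\lambda-\lambda')$. Finally, $\ell^p(\Z^K)$ is a convolution algebra because $p\le1$.
\end{proof}

As usual, it follows that $\|\ad_X^iX'\|_{n,1}\le i!\,(M^C\|X\|_{n,3/2})^i\|X'\|_{n,3/2}$.

\begin{lemma}\label{lem:twist}
If $|T_{kj}|\lesssim b_{kj}$, the field $\cT=\sum_{k,j}T_{kj}(I_j-\xi_j)\partial_{\vp_k}$ satisfies $\|\cT\|_{n,2}\pq\eps_n^2$.
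\end{lemma}

\begin{proof}
The pairs (output; inputs) that occur are $(0;\emptyset)$, $(0;j,-j)$, $(q;q)$ and $(q;q,j,-j)$. The coefficients satisfy (G), after division by $K^2\rho$ in the first and third cases. The only exception is the case $j=|q|$, where (H) holds.

It remains to check that $\Theta_n$ does not increase the values of the labellings. The pair $j,-j$ contributes a nonpositive power of $\Theta_n(j)$: if one entry has the label $\{1,2,3\}$, the other is unlabelled. If the input $q$ and the output $q$ have the same label, their powers cancel. Otherwise the input contributes a nonpositive power. The output then contributes a positive power only if its label is a singleton; that power is $1$, and the input is unlabelled and contributes $-3$. We conclude by Lemma \ref{lem:GH}.
\end{proof}

The norms above involve few derivatives. The next lemma recovers the decay $A_a$, and an estimate in the dual regularity. For a tangent vector, omitting $\vp_0$, we set
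\[
|\delta x|_\flat=\sum_{1\le k\le K}\Big(\frac{|\delta y_k|}\rho+|\delta\vp_k|\Big)+\sum_{|a|>K}\Big(\frac{|a|}{K+1}\Big)^{\tau-s'}\frac{|\delta z_a|}R.
\]

\begin{lemma}\label{lem:point}
Let $x$ satisfy $|\operatorname{Im}\vp_k|\le1/2$, $|y_k|\le5\rho/4$ and $|z_a|\le10A_a$. Then the Cartesian components of $X$ and its differential satisfy
\[
|X(x)_a|\pq\|X\|_{n,3/2}\,A_a/|a|\quad(a\in\Z^*),\qquad|dX(x)\delta x|_\flat\pq\|X\|_{n,3/2}\,|\delta x|_\flat.
\]
\end{lemma}

\begin{proof}
Put $K_+=K+1$, so that $2^{-s}\eps_n\le A_{K_+}\le\eps_n$. For any choice of a distinguished input $a_1$,
\begin{equation}\label{gain}
w_n(q;a)\ge\frac{|a_1|}{K+2}\prod_{i\ge2}e_\emptyset(a_i).
\end{equation}
Indeed, take $k=a_1$ and give $a_1$ the label $\{1\}$. If $q=a_1$, also add a fictitious entry labelled $\{2,3\}$, with $j\in\{K+1,K+2\}\setminus\{|k|\}$. Moreover, by \eqref{hier},
\begin{equation}\label{others}
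\sum_{|a|>K}\Big(\frac{|a|}{K_+}\Big)^{s'-\tau}\frac{|z_a|}{Re_\emptyset(a)}\lesssim\frac{K_+^{7+3/\eta}}M\le M^{-1/2}.
\end{equation}
Thus the sum over the inputs $a_2,\dots,a_d$ gains $M^{-(d-1)/2}$, while the bound on $\operatorname{Im}\vp$ gains $e^{-|\ell|/2}$. These gains absorb any factor $(1+d+|\ell|)^{s+2}$.

For $|a|\le K$, the first estimate follows from $\rho\le\xi_{|a|}\le2A_a^2$ and $K\pq1$. For an output $|q|>K$, we distinguish the largest input. It is determined by the others, and $|q|\le(d+|\ell|)|a_1|$. Hence $A_{a_1}/|a_1|\le(d+|\ell|)^{s+1}A_q/|q|$, and \eqref{gain} and \eqref{others} conclude. If $d=0$, we use $|q|\le K|\ell|$ and $R\pq A_K$ instead.

The derivatives in $\vp$ and $y$ are bounded by Cauchy's estimates. For a derivative in $z_{a_1}$, we use \eqref{gain}, \eqref{others} and the following consequence of translation invariance, raised to the power $s'-\tau$:
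\[
\frac{|a_1|}{K_+}\le(1+d+|\ell|)\,\frac{\max(|q|,K_+)}{K_+}\prod_{i\ge2}\frac{|a_i|}{K_+}.\qedhere
\]
\end{proof}

Suppose that $M^C\|X\|_{n,3/2}$ is small. Then the flow $\psi^t$ of $X$ maps $D_n$ into $D_{n,5/4}$ for $|t|\le1$. By Picard iteration and Gr\"onwall's lemma, $\psi^t-\Id$ satisfies the two estimates of Lemma \ref{lem:point} at the points of $D_n$ with $|\operatorname{Im}\vp_k|\le1/4$ and $|z_a|\le4A_a$.

Normal forms are unbounded fields, and we use conjugacy relations only at points where $|z_a|\lesssim A_a$. The flow preserves this decay, so the normal forms take values in $\ell^1_6$ along it. The usual computation giving $(\psi^1)^*=e^{\ad_X}$ is therefore valid.

\subsection{Opening new modes}
At step $n$, a mode $k$, or a leg $\pm k$, is \emph{strong} if $A_k>\eps_n\Gamma^{-0.9}$, and \emph{weak} otherwise. Let $K^*$ be the number of strong modes, so that $\max(1,K_n)\le K^*\le K_{n+1}$.

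Let $\xi$ and $\xi'$ be centres of levels $n$ and $n+1$, with $|\xi_k'-\xi_k|\le\rho_n/2$ for $k\le K_n$. Then $D_{n+1,2}\subset D_n$. Let $P$ be a real reversible field with $\|P\|_{n,1}\le E_n$. For $\ell'=(\ell,\ell'')\in\Z^{K_n}\times\Z^{K_{n+1}-K_n}$, we define the envelope
\[
\env(\ell')=\big(e^2M^{-1/4}\big)^{|\ell''|}e^{\varsigma_{n,1}|\ell|}\|P_\ell\|_{n,1}.
\]
It does not depend on $\xi'$. Since $K_{n+1}M^{-p/4}$ is small,
\begin{equation}\label{env}
\sum_{\ell'}\env(\ell')^p\le2E_n^p.
\end{equation}
The terms of $P$ with harmonic $0$ commute with all rotations. By reversibility they do not move the actions, and their sum has the form $\sum_{k\ge0}Z_k(I)\partial_{\vp_k}$, where $Z_k$ is real for real $I$.

\begin{lemma}\label{lem:open}
Let $X$ be a sum of terms of $P$, rewritten in the coordinates centred at $\xi'$. Then
\begin{equation}\label{open}
e^{\varsigma_{n+1,2}|\ell'|}\|X_{\ell'}\|_{n+1,2}\pq\Gamma^\kappa e^{-4^{-n}|\ell'|/2}\env(\ell')
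\end{equation}
with the following values of $\kappa$:
\begin{itemize}
\item[(a)] $\kappa=2.3$ in all cases;
\item[(b)] $\kappa=-2.2$ if all the terms have at least five weak legs;
\item[(c)] $\kappa=-2.1$ if all the terms have exactly four weak legs and $\sum_{k>M}|m_k|=4$.
\end{itemize}
Moreover, let $Z^{\rm aff}_k$ be the Taylor polynomial of degree one of $Z_k$ at $\xi'$. Then
\begin{gather}
|Z_k(\xi')|\pq\Gamma^{0.3}E_n,\qquad|\partial_{I_j}Z_k(\xi')|\pq\Gamma^{0.3}E_n\eps_n^{-2}b_{kj},\label{aff}\\
\Big\|\sum_k(Z_k-Z_k^{\rm aff})\partial_{\vp_k}\Big\|_{n+1,2}\pq\Gamma^{-3.7}E_n.\label{rem}
\end{gather}
\end{lemma}

\begin{proof}
Call a leg $a$ \emph{opened} if $K_n<|a|\le K_{n+1}$. An opened input becomes $(\xi'_k+y_k)^{1/2}e^{\pm i\vp_k}$. An opened output produces two terms, through
\[
\dot y_k=z_{-k}\dot z_k+z_k\dot z_{-k},\qquad2i\dot\vp_k=\dot z_k/z_k-\dot z_{-k}/z_{-k}.
\]
We compare the sizes before and after this substitution.

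\smallskip\noindent$\bullet$ \emph{Weights.} A labelling of the new term gives a labelling of the old one, with the same $k,j$ and with the opened inputs unlabelled. If the output $q$ is opened, it differs from all the $k_i$, and $e_S(q)/e_S(0)\pq1$ at level $n$. The quotient $\Theta_{n+1}/\Theta_n$ lies between $1$ and $\Gamma^{0.1}$. It increases a value only through the output, with exponent at most $3$, or through an input labelled $\{1,2,3\}$, with exponent $1$. The two cannot happen together. So the weight is multiplied by a factor $\pq\Gamma^{0.3}/\prod_{\rm opened}e_\emptyset(a_i)$, the product being over the opened inputs.

\smallskip\noindent$\bullet$ \emph{Inputs.} An opened input gives a factor at most $2A_a/(R_ne_\emptyset(a))$. Any other input gives $2R_{n+1}/R_n$. In both cases the factor is at most $M^{-1/2}$, and at most $M^{-1/2}\Gamma^{-0.9}$ for a weak input.

\smallskip\noindent$\bullet$ \emph{Output.} An old output of type $\vp$ or $y$ gives $1$ or $\rho_n/\rho_{n+1}$. An opened output $q$ gives $2R_nA_q/\rho_{n+1}$ or $R_n(\xi'_{|q|})^{-1/2}$. Any other output gives $R_n/R_{n+1}$. These factors are $\pq\Gamma^2$, and $\pq\Gamma^{1.1}$ if the output is a weak leg.

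\smallskip
So the size of a term of degree $d$ with $D$ weak legs is multiplied by a factor $\pq\Gamma^{2.3-0.9D}M^{-d/2}$. Choosing the opened inputs costs $(1+2K_{n+1})^d\le M^{d/4}$, and $d\ge|\ell''|-1$. This proves (a) and (b).

\smallskip\noindent$\bullet$ \emph{Case} (c). The four weak legs have modulus larger than $M$, so they are not opened, and no two weak inputs are opposite. The radii and the output give a factor $\pq\Gamma^{-2}$. On each weak leg, $\Theta_{n+1}/\Theta_n=\Gamma^{0.1}$ exactly. We claim that in every labelling the total exponent of this quotient is at most $-1$.

If there are four weak inputs, one is unlabelled and the exponent is at most $-3+1$. Otherwise there are three weak inputs and a weak output. If $0$, $1$ or $2$ of these inputs are labelled, the exponent is at most $-9+3$, $-6+2$ or $-3$ respectively. If all three are labelled, no leg contributes positively. They are not $k,j,-j$, so one of them contributes $-1$. This proves the claim and (c).

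\smallskip\noindent$\bullet$ \emph{The terms with harmonic $0$.} The opened variables enter $Z_k$ only through $I_j=\xi'_j+y_j$, so no square root appears. We may therefore repeat the computation with the larger radii $\rho_n/4$ and $R_n/M$ in place of $2\rho_{n+1}$ and $2R_{n+1}$. Each input still gains $M^{-1/2}$, and the output now costs a factor $\pq1$. With these radii, the norm of $\sum Z_k\partial_{\vp_k}$ is $\pq\Gamma^{0.3}E_n$. Returning to the radii of level $n+1$ gains a factor $\pq\Gamma^{-2}$ for each power of $y_j$ or $z_jz_{-j}$. By the Schwarz lemma, this gives \eqref{rem}.

The empty labelling gives the first bound in \eqref{aff}. For the second, let $K=K_{n+1}$. If $k,j\le K$, use Cauchy's estimate and $b_{kj}\ge1/K$. If $j\le K<k$, use Cauchy's estimate and \eqref{gain}. If $j>K$, give the inputs $j,-j$ the labels $\{2\},\{3\}$, and if $k>K$ also give the input $k$ the label $\{1\}$. The value of this labelling is $1/b_{kj}$.
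\end{proof}

\section{Control of the small divisors}\label{sec:sd}

\subsection{Cells and charts}
Put $r_k=\eps k^{-s}X_k$ and $u(r)_{\pm k}=r_ke^{\pm i\alpha_k}$, so that $u^0=u(r)$. The set
\[
\cG=\{r:\ \gamma^2k^{-7/8}A_k\le r_k\le A_k\text{ for all }k\}
\]
corresponds to $\gamma k^{-3/4}\le X_k\le\gamma^{-1}k^{1/8}$. Our hypotheses give $\Pb(r\notin\cG)\lesssim\gamma^2$. They also show that the density of $r_k/A_k$ on $[0,1]$ is at most $2C_0\gamma^{-2}k^{1/4}$. Let $\Pb_i$ be the law of $r$ with its $i$-th marginal replaced by the uniform law on $[0,A_i]$.

Let $l_{k,n}$ be the largest of the numbers $A_k,A_k/2,A_k/4,\dots$ that does not exceed $\eps_n^2M^{-3}/A_k$. A \emph{cell} of level $n$ is a product $\cC=\prod\cC_k$, where $\cC_k$ is a dyadic subinterval of $[0,A_k]$ of length $l_{k,n}$. Cells form nested finite partitions. We set
\[
\cU(\cC)=\{r\in\mathbb C^{\N^*}:\operatorname{dist}(r_k,\cC_k)\le l_{k,n}\},\qquad\varpi_a=|a|^\tau A_a,\qquad\|\delta r\|_*=\sum_k\varpi_k|\delta r_k|.
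\]
Splitting the sum at $k=(K_n+1)M^{2/s'}$, we get
\begin{equation}\label{diam}
\sum_k\varpi_kl_{k,n}\le\sum_kk^\tau\min(A_k^2,\eps_n^2M^{-3})\le\eps_n^2M^{-2}.
\end{equation}
If $\cC$ meets $\cG$, then $|r_k|\ge\frac12\gamma^2k^{-7/8}A_k$ on $\cU(\cC)$ for $k\le K_n$. For such $r$, the norm
\[
|\delta x|=\sum_{1\le k\le K_n}\frac{\varpi_k}{|r_k|}\big(|\delta y_k|+\rho_n|\delta\vp_k|\big)+\sum_{|a|>K_n}\varpi_a|\delta z_a|
\]
satisfies $|\delta x|\pq\eps_n^2|\delta x|_\flat\pq|\delta x|$. Finally we put
\[
\sigma_n=\eps_0^{9/10}+\sum_{i<n}\delta_i\le\eps_0^{4/5},\qquad\sigma'_n=\eps_0^{9/10}+\sum_{i<n}\eps_i^{1/(10s)}\le\frac1{10},
\]
and we let $T^0_{kj}$ be the matrix of Proposition \ref{prop:reg}: it is diagonal for $k\ge1$, and $T^0_{0j}=6c_3$.

\begin{definition}[Charts]
Let $\cC$ be a cell of level $n$ that meets $\cG$. A \emph{chart} over $\cC$ consists of centres $\xi$, a normal form $\cN$, a real reversible field $P$ with $\|P\|_{n,1}\le E_n$, and a holomorphic map $G:\cU(\cC)\to D_n$ sending real points to real points. The coordinate $\vp_0$ is omitted in $G$. We require the following.
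\begin{itemize}
\item[(C1)] $|\omega_k(0)-k^3|\le\sigma_n\eps_0^2$ and $|T_{kj}-T^0_{kj}|\le\sigma_nb_{kj}$ for $k\ge0$, $j\ge1$.
\item[(C2)] The point $x=G(r)$ satisfies $|y_k|\le\rho_n/2$ and $|x_a-u(r)_a|\le\sigma_nA_a/|a|$ for all $a\in\Z^*$.
\item[(C3)] The vector $\delta x=dG(r)\delta r$ satisfies
\[
\sum_{1\le k\le K_n}\frac{\varpi_k}{|r_k|}\big(|\delta y_k-2r_k\delta r_k|+\rho_n|\delta\vp_k|\big)+\sum_{|a|>K_n}\varpi_a|\delta z_a-u(\delta r)_a|\le\sigma_n'\|\delta r\|_*.
\]
\end{itemize}
\end{definition}

By Proposition \ref{prop:reg}, $\|P_0\|_{0,1}\lesssim R_0^3$ and $\|\Phi_0^{\pm1}-\Id\|_{0,3/2}\lesssim R_0$. So, by Lemma \ref{lem:point}, the map $G(r)=\Phi_0^{-1}(u(r))$ defines a chart over every cell of level $0$ that meets $\cG$.

Given a chart, we regard the actions $I_k$ of $G(r)$ as functions of $r$. By (C2) and (C3),
\begin{equation}\label{lip}
\sum_k|\delta I_k|\lesssim\|\delta r\|_*\qquad\text{on }\cU(\cC).
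\end{equation}
Suppose that $k>K_n$ and $|r_k|\ge\frac12\gamma^2k^{-7/8}A_k$. Then (C2) gives
\[
|z_{\pm k}-u(r)_{\pm k}|\le2\sigma_n\gamma^{-2}k^{-1/8}|r_k|\le\zeta_n|r_k|,\qquad\zeta_n:=\eps_n^{1/(8s)}.
\]
Since $\delta I_k=z_{-k}\delta z_k+z_k\delta z_{-k}$, we deduce
\begin{equation}\label{dI}
\frac{|\delta I_k-2r_k\delta r_k|}{|r_k|}\le(1+\zeta_n)\sum_\pm|\delta z_{\pm k}-u(\delta r)_{\pm k}|+2\zeta_n|\delta r_k|.
\end{equation}
Together with (C3), this yields
\begin{equation}\label{dI2}
\sum_{k\ge1}\frac{\varpi_k}{r_k}|\delta I_k-2r_k\delta r_k|\le\frac12\|\delta r\|_*\qquad\text{on }\cC\cap\cG.
\end{equation}

\subsection{Probability estimates}
We call an integer vector $m$ \emph{active} at step $n$ if it is supported in $[1,M^2]$, if $|m|\le L+4$ and $\sum_{k>K^*}|m_k|\le4$, and if $m_k\ne0$ for some $k\le K^*$. Given a chart, we set
\[
h_m(r)=\sum_{k\ge1}m_k\omega_k(I),\qquad g_j=\sum_{k\ge1}m_kT_{kj}.
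\]
For active $m$, (C1) gives $|g_j|\lesssim jL$ and $|g_j|\pq1$ for all $j$.

\begin{proposition}\label{prop:proba}
If $m$ is active, then
\[
\Pb\big(r\in\cC\cap\cG,\ |h_m(r)|<2\Delta\big)\pq\Gamma^{-0.1}\sum_{i\le K_{n+1}}\Pb_i(\cC).
\]
\end{proposition}

\begin{proof}
\noindent$\bullet$ \emph{Step 1: the twist.} We have $\sum_jj^{-3/2}b_{kj}\le5k^{-1/2}$. By \eqref{A}, $|T_k^0|\ge c_*k$ for some $c_*>0$. Hence (C1) gives
\[
\sum_{j\le K^*}j^{-3/2}|g_j|\ge(c_*-5\sigma_n)\sum_{k\le K^*}|m_k|k^{-1/2}-20\sigma_n(K^*)^{-1/2}\gtrsim(K^*)^{-1/2}.
\]
So $|g_j|\gtrsim(K^*)^{-1/2}$ for some $j\le K^*$.

\smallskip\noindent$\bullet$ \emph{Step 2: a good direction.} Let $r\in\cC\cap\cG$. Let $S$ be the maximum of $|g_k|r_k/\varpi_k$, attained at $k=i$. By Step 1,
\[
\gamma^2(K^*)^{-\tau-2}\lesssim S\lesssim Li^{1-\tau}.
\]
Thus $1\pq S$ and $(i/K^*)^{\tau-1}\lesssim L\gamma^{-2}(K^*)^3$. Since $(K^*)^{s'}\le1/\eps_{n+1}$ and $\tau=5/\eta$, \eqref{hier} gives
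\begin{equation}\label{Ai}
A_i\ge M^{-4}A_{K^*}\ge M^{-4}\eps_n\Gamma^{-0.9}.
\end{equation}
In particular $i\le K_{n+1}$, and $\varpi_i\pq A_i$. Applying \eqref{dI2} to the $i$-th coordinate vector, we find
\[
|\partial_{r_i}h_m(r)|\ge2|g_i|r_i-\tfrac12S\varpi_i\ge S\varpi_i\ge M^{-C}A_i.
\]

\noindent$\bullet$ \emph{Step 3: integration on lines.} Fix $i$ satisfying \eqref{Ai}, and fix the other coordinates in $\cC$. By \eqref{lip}, $|\partial_{r_i}h_m|\pq A_i$ on $\cU(\cC)$. By Cauchy's estimate, $|\partial^2_{r_i}h_m|\pq A_i/l_{i,n}$ on $\cC_i$. We can therefore cut $\cC_i$ into a number $\pq1$ of intervals, on each of which $\partial_{r_i}h_m$ varies by at most $M^{-C}A_i/2$. So the set where $|h_m|<2\Delta$ and $|\partial_{r_i}h_m|\ge M^{-C}A_i$ has length $\pq\Delta/A_i$. By \eqref{Ai}, its relative length in $\cC_i$ is
\[
\pq\frac\Delta{A_il_{i,n}}\pq\frac{\Delta}{\eps_n^2\Gamma^{-1.8}}=\Gamma^{-0.1}.
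\]
The density of $r_i/A_i$ is $\pq1$. We conclude by Fubini's theorem and a sum over $i$.
\end{proof}

\section{The KAM normal form}\label{sec:kam}

\begin{proposition}[Iteration step]\label{prop:step}
Let $(\xi,\cN,P,G)$ be a chart over a cell $\cC$ of level $n$. There is a family of cells of level $n+1$ contained in $\cC$, called \emph{good}, such that
\begin{equation}\label{loss}
\Pb(r\in\cC\cap\cG,\ r\text{ is in no good cell})\pq\Gamma^{-0.05}\sum_{i\le K_{n+1}}\Pb_i(\cC).
\end{equation}
Over each good cell there are a chart $(\xi',\cN',P',G')$ and a real field $\chi$ commuting with the reflection, with
\begin{equation}\label{chi}
\|\chi\|_{n+1,3/2}\pq\Gamma^{4.2}E_n\eps_n^{-2}.
\end{equation}
The time one map $\psi$ of $\chi$ sends $D_{n+1}$ into $D_n$, and $\psi\circ G'=G$, $\psi^*(\cN+P)=\cN'+P'$.
\end{proposition}

Note that $M^C\Gamma^{4.2}E_n\eps_n^{-2}\le\delta_n$ for each of our constants $C$.

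\begin{proof}
Let $\cC'\subset\cC$ be a cell of level $n+1$ that meets $\cG$, and choose $r^*\in\cC'\cap\cG$.

\smallskip\noindent$\bullet$ \emph{Step 1: the new centres and frequencies.} For $k\le K_{n+1}$, let $\xi_k'$ be the $k$-th action of $G(r^*)$. By (C2), these are centres of level $n+1$, and $|\xi'_k-\xi_k|\le\rho_n/2$ for $k\le K_n$. By \eqref{diam} and \eqref{lip},
\begin{equation}\label{inside}
\sum_{k\le K_{n+1}}|I_k-\xi_k'|\le\rho_{n+1}/4,\qquad\sum_{k>K_{n+1}}|I_k|\pq\eps_{n+1}^2\qquad\text{on }\cU(\cC').
\end{equation}
We define $\cN'$ by $\omega_k'=\omega_k+Z_k^{\rm aff}$, with the notation of Lemma \ref{lem:open}. By \eqref{aff}, it satisfies (C1) at level $n+1$. Put $\bar\omega=\omega'(\xi')$ and write $\cN'=\sum\bar\omega_k\partial_{\vp_k}+\cT$. We have
\begin{equation}\label{omegabar}
|\bar\omega_k-k^3|\lesssim\eps_0^2,\qquad\|\cT\|_{n+1,2}\pq\eps_{n+1}^2=\Gamma^{-0.1}\Delta,
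\end{equation}
the second bound coming from Lemma \ref{lem:twist}.

\smallskip\noindent$\bullet$ \emph{Step 2: the good cells.} For $\ell'\in\Z^{K_{n+1}}$, let $\mathcal M(\ell')$ be the set of active vectors whose restriction to $[1,K_{n+1}]$ is $\ell'$. It has at most $(2M^2+1)^4$ elements. Call $\ell'$ \emph{resonant} if $|\bar\omega\cdot m|<\Delta$ for some $m\in\mathcal M(\ell')$. We declare $\cC'$ good if
\begin{equation}\label{good}
\sum_{\ell'\text{ resonant}}\env(\ell')^p\le\Gamma^{-0.05}E_n^p.
\end{equation}
For $r\in\cC'$ and active $m$, \eqref{aff} and \eqref{inside} give $|h_m(r)-\bar\omega\cdot m|\pq\Gamma^{0.3}E_n+\eps_{n+1}^2$. This difference is therefore less than $\Delta$. Hence, if $\cC'$ is not good, the function
\[
r\longmapsto\sum_{\ell'}\env(\ell')^p\sum_{m\in\mathcal M(\ell')}\mathbf 1_{|h_m(r)|<2\Delta}
\]
exceeds $\Gamma^{-0.05}E_n^p$ on $\cC'$. This function depends only on the chart over $\cC$. By \eqref{env} and Proposition \ref{prop:proba}, its integral over $\cC\cap\cG$ is $\pq\Gamma^{-0.1}E_n^p\sum_i\Pb_i(\cC)$. Markov's inequality gives \eqref{loss}.

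\smallskip\noindent$\bullet$ \emph{Step 3: the terms that are kept.} From now on $\cC'$ is good. Let $P^\flat$ be the sum of the terms of $P$ that have at most four weak legs and whose harmonic $m$, with restriction $\ell'$ to $[1,K_{n+1}]$, satisfies
\[
m\ne0,\qquad\sum_{k>M}|m_k|\le3,\qquad|\ell'|\le L,\qquad\ell'\text{ is not resonant}.
\]
Define $P^\sharp$ by $\cN+P=\cN'+P^\flat+P^\sharp$. By Lemma \ref{lem:open} and \eqref{env}, the $\|\cdot\|_{n+1,2}$ norms of the parts of $P^\sharp$ are $\pq E_n$ times the following factors:
\begin{itemize}
\item $\Gamma^{-3.7}$ for $m=0$, by \eqref{rem};
\item $\Gamma^{-2.2}$ for at least five weak legs, by (b);
\item $\Gamma^{-2.1}$ for four weak legs with $\sum_{k>M}|m_k|=4$, by (c);
\item $\Gamma^{2.3}\eps_n$ for $|\ell'|>L$, by (a);
\item $\Gamma^{2.3-0.05/p}=\Gamma^{-2.7}$ for resonant $\ell'$, by (a) and \eqref{good}.
\end{itemize}
Thus
\begin{equation}\label{sharp}
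\|P^\sharp\|_{n+1,2}\pq\Gamma^{-2.1}E_n,\qquad\|P^\flat\|_{n+1,2}\pq\Gamma^{2.3}E_n.
\end{equation}

\smallskip\noindent$\bullet$ \emph{Step 4: the homological equation.} Every harmonic of $P^\flat$ satisfies $|\bar\omega\cdot m|\ge\Delta$. If $m$ is active, this holds by construction. If $m$ vanishes on the strong modes, then $|m|\le4$, and we use \eqref{no4} and \eqref{omegabar}. In the remaining case, $m_k\neq0$ for some $k>M^2$. Write $m$ as a list of $|m|$ signed modes. At most three have modulus larger than $M$, and the moduli of the others add up to at most $LK_{n+1}+3M\le4M$. Lemma \ref{lem:arith}(i) gives $|\sum k^3m_k|\ge M^4/4$, and we conclude by \eqref{omegabar}.

The operator $\cD=\ad_{\sum\bar\omega_k\partial_{\vp_k}}$ multiplies a term by $i\bar\omega\cdot m$, and $\ad_\cT$ preserves harmonics. So we may define
\[
\chi=\sum_{i=0}^{49}(-\cD^{-1}\ad_\cT)^i\,\cD^{-1}P^\flat.
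\]
It solves
\[
[\chi,\cN']=-P^\flat+P^\natural,\qquad P^\natural=(\ad_\cT\cD^{-1})^{50}P^\flat.
\]
By Lemma \ref{lem:bracket} and \eqref{omegabar}, each application of $\ad_\cT\cD^{-1}$ gains a factor $\pq\Gamma^{-0.1}$ when $\lambda$ decreases by $1/100$. This gives \eqref{chi} and $\|P^\natural\|_{n+1,3/2}\pq\Gamma^{-2.7}E_n$. The selection of terms is invariant under $m\mapsto-m$. Hence $P^\flat$ is real and reversible, and $\chi$ is real and commutes with the reflection.

\smallskip\noindent$\bullet$ \emph{Step 5: the new perturbation.} The map $\psi$ sends $D_{n+1}$ into $D_{n+1,5/4}\subset D_n$. We have $\psi^*(\cN+P)=\cN'+P'$, where
\[
P'=P^\sharp+P^\natural+\sum_{i\ge1}\frac{\ad_\chi^i(P^\flat+P^\sharp)}{i!}+\sum_{i\ge1}\frac{\ad_\chi^i(P^\natural-P^\flat)}{(i+1)!}.
\]
This field is real and reversible. The two series have norm $\pq\Gamma^{6.5}\eps_n^{-2}E_n^2\le\Gamma^{-40}E_n$. With \eqref{sharp}, we get $\|P'\|_{n+1,1}\pq\Gamma^{-2.1}E_n$. Since $E_{n+1}=\Gamma^{-2.05}E_n$, it follows that $\|P'\|_{n+1,1}\le E_{n+1}$.

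\smallskip\noindent$\bullet$ \emph{Step 6: the map $G'$.} Let $r\in\cU(\cC')$. By (C2) and \eqref{inside}, the point $G(r)$ satisfies $|y_k|\le\rho_{n+1}/4$, $|\operatorname{Im}\vp_k|\le1/4$ and $|z_a|\le3A_a$ in the new coordinates. So $G'=\psi^{-1}\circ G$ is well defined, and Lemma \ref{lem:point} and \eqref{chi} give (C2) at level $n+1$.

For (C3), we first write $dG(r)\delta r$ in the new coordinates. The old angles contribute less than before, since $\rho_{n+1}\le\rho_n$. The new actions are estimated by \eqref{dI}. The new angles satisfy
\[
\rho_{n+1}\frac{|\delta\vp_k|}{|r_k|}\le\frac{2\rho_{n+1}}{|r_k|^2}\big(|\delta z_k|+|\delta z_{-k}|\big)\le M^{-1/2}\big(|\delta z_k|+|\delta z_{-k}|\big).
\]
The constant in (C3) thus increases by $O(\zeta_n)$. By Lemma \ref{lem:point}, applying $d\psi^{-1}$ increases it by at most $3\delta_n$. The total increase is less than $\eps_n^{1/(10s)}$, as required.
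\end{proof}

\section{Description of the dynamics}\label{sec:dyn}

We now prove Theorem \ref{main}.

\subsection{The set of initial data}
We start from the charts of level $0$ and iterate Proposition \ref{prop:step}. At step $n$, in each cell carrying a chart, we also discard the points where $|h_m|<2\Delta_n$ for some $m\ne0$ supported in $[1,\min(n,K^*)]$ with $|m|\le n$. These vectors are active, and there are at most $(2n+1)^n\le M_n$ of them.

For each $i$, the sum of $\Pb_i(\cC)$ over the cells of a given level is at most $1$. By \eqref{loss} and Proposition \ref{prop:proba}, the probability lost at step $n$ is therefore $\pq\Gamma_n^{-0.05}$. The points of $\cG$ that are never discarded form a Borel set, whose complement has probability
\[
\lesssim\gamma^2+\sum_n\Gamma_n^{-0.04}.
\]
This is at most $\eps^c$ for some $c=c(s)>0$. We fix $r$ in this Borel set. It lies in a nested sequence of cells, with charts $(\xi^{(n)},\cN_n,P_n,G_n)$ and maps $\psi_n$.

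\subsection{Convergence of the changes of variables}
The map $\Phi_n=\Phi_0\circ\psi_0\circ\dots\circ\psi_{n-1}$ is holomorphic on $D_n$ and pulls \eqref{gauged} back to $\cN_n+P_n$. Its $u$ component is bounded in $\ell^1_6$, and its shift of $\vp_0$ is bounded, uniformly in $n$. Let $x_n=G_n(r)$, with $\vp_0$ chosen so that $\Phi_n(x_n)=(0,u^0)$. Then $x_n=\psi_n(x_{n+1})$. The maps
\[
(Y_n(\vartheta),V_n(\vartheta))=\Phi_n(\cR_\vartheta x_n)
\]
are continuous from $\T^\infty$ to $\R\times\ell^1_6$.

The points $\psi_n(\cR_\vartheta x_{n+1})$ and $\cR_\vartheta x_n=\cR_\vartheta\psi_n(x_{n+1})$ are both close to $\cR_\vartheta x_{n+1}$. By \eqref{chi}, their distance is $\pq\delta_n$ in the coordinates $(\vp_0,\vp,y/\rho_n,z/R_n)$ of level $n$. In these coordinates they are at distance at least $1/4$ from the boundary of $D_n$. By Cauchy's estimate, $(Y_{n+1},V_{n+1})-(Y_n,V_n)$ is $\pq\delta_n$, uniformly in $\vartheta$. So $(Y_n,V_n)$ converges uniformly to a continuous map $(\widetilde Y,V)$, with $\widetilde Y(0)=0$ and $V(0)=u^0$.

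Starting from (C2), we apply Lemma \ref{lem:point} successively to $\psi_{n-1},\dots,\psi_0,\Phi_0$. This gives
\[
|V_n(\vartheta)_k-e^{i\vartheta_k}u^0_k|\le2\sigma_nA_k/k\le2\eps_0^{4/5}\gamma^{-2}r_k\le\eps^{3/4}r_k.
\]
Hence \eqref{close} holds. Since $r_k\le A_k$, the map $V$ is continuous with values in $H^{s-1}$.

\subsection{The frequencies}
Let $\omega^{[n]}_k$ be the frequencies of $\cN_n$ at the actions of $x_n$. By \eqref{aff}, \eqref{inside} and \eqref{chi},
\[
|\omega_k^{[n+1]}-\omega_k^{[n]}|\lesssim\la k\ra\,\delta_n\eps_n^2\qquad(k\ge0).
\]
So they converge to limits $\widetilde\omega_k$. By (C1) and (C2),
\begin{equation}\label{freq2}
|\widetilde\omega_k-k^3-T_k^0r_k^2|\lesssim k\eps_0^{2.8}\qquad(k\geq1).
\end{equation}
Let $m\ne0$ be a finitely supported integer vector. For large $n$ we have $|m\cdot\omega^{[n]}|=|h_m(r)|\ge2\Delta_n$, while $|m\cdot(\widetilde\omega-\omega^{[n]})|\lesssim n^2\delta_n\eps_n^2$, which is less than $\Delta_n$. Therefore $(\widetilde\omega_k)_{k\ge1}$ is rationally independent.

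\subsection{Conclusion}
The orbit of $\cN_n$ issued from $x_n$ is a rotation with frequencies $\omega^{[n]}$. Its image under $\Phi_n$ is
\[
t\longmapsto\big(\omega_0^{[n]}t+Y_n(\omega^{[n]}t),\,V_n(\omega^{[n]}t)\big).
\]
This curve solves \eqref{gauged} up to the error $d\Phi_n\cdot P_n$, which is $\pq E_n$ in $\R\times\ell^1_6$ by Cauchy's estimate. We pass to the limit in the integral form of each scalar equation. It follows that $(\widetilde\omega_0t+\widetilde Y(\widetilde\omega t),V(\widetilde\omega t))$ is a global solution of \eqref{gauged} with datum $(0,u^0)$.

Undoing the gauge and the rescaling of time gives a global solution of \eqref{gKdV} of the form \eqref{form}, with
\[
\omega_k=(2\pi)^3\widetilde\omega_k,\qquad v=(2\pi)^2\widetilde\omega_0,\qquad Y=\widetilde Y/(2\pi).
\]
Solutions that are continuous in $H^4$ are unique, by the usual $L^2$ estimate on the difference of two solutions. So this is the solution issued from $u^0$. The formula for the shift is the equation for $\vp_0$, \eqref{freq} follows from \eqref{freq2}, and \eqref{actions} follows from \eqref{close}. Finally, $u(t)$ is a continuous function of the point $(\omega t,vt)$ of the compact group $\T^\infty\times\T$, with values in $H^{s-1}$. It is therefore almost periodic. \qed

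\begin{thebibliography}{BCGP24}
\bibitem[AM93]{AM93} M. Aizenman, S. Molchanov, \emph{Localization at large disorder and at extreme energies: an elementary derivation}, Comm. Math. Phys. 157 (1993).
\bibitem[BC24]{BC24} J. Bernier, N. Camps, \emph{Long time stability for cubic nonlinear Schr\"odinger equations on non-rectangular flat tori}, arXiv:2402.04122.
\bibitem[BFG20]{BFG20} J. Bernier, E. Faou, B. Gr\'ebert, \emph{Rational normal forms and stability of small solutions to nonlinear Schr\"odinger equations}, arXiv:1812.11414.
\bibitem[BG21]{BG21} J. Bernier, B. Gr\'ebert, \emph{Long time dynamics for generalized Korteweg--de Vries and Benjamin--Ono equations}, Arch. Ration. Mech. Anal. 241 (2021); arXiv:2006.04397.
\bibitem[BGR24]{BGR24} J. Bernier, B. Gr\'ebert, T. Robert, \emph{Infinite dimensional invariant tori for nonlinear Schr\"odinger equations}, arXiv:2412.11845.
\bibitem[BP26]{BP26} J. Bernier, M. Procesi, \emph{Lagrangian invariant tori for completely resonant nonlinear Schr\"odinger equations}, arXiv:2610.26044.
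\bibitem[BCGP24]{BCGP24} L. Biasco, L. Corsi, G. Gentile, M. Procesi, \emph{Asymptotically full measure sets of almost-periodic solutions for the NLS equation}, arXiv:2412.02648.
\bibitem[BMP23]{BMP23} L. Biasco, J. E. Massetti, M. Procesi, \emph{Small amplitude weak almost periodic solutions for the 1d NLS}, Duke Math. J. (2023); arXiv:2106.00499.
\bibitem[Bou00]{Bou00} J. Bourgain, \emph{On diffusion in high-dimensional Hamiltonian systems and PDE}, J. Anal. Math. 80 (2000).
\bibitem[Bou05]{Bou05} J. Bourgain, \emph{On invariant tori of full dimension for 1D periodic NLS}, J. Funct. Anal. 229 (2005).
\bibitem[Con24]{Con24} H. Cong, \emph{The existence of full dimensional KAM tori for nonlinear Schr\"odinger equation}, Math. Ann. 390 (2024).
\bibitem[Hua26]{Hua26} G. Huang, \emph{Infinite-dimensional invariant tori for generalized Benjamin--Ono equations on the circle}, arXiv:2612.03140.
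\bibitem[KP03]{KP03} T. Kappeler, J. P\"oschel, \emph{KdV \& KAM}, Springer, 2003.
\bibitem[Kuk04]{Kuk04} S. Kuksin, \emph{Fifteen years of KAM for PDE}, Amer. Math. Soc. Transl. Ser. 2, 212 (2004).
\bibitem[KP96]{KP96} S. Kuksin, J. P\"oschel, \emph{Invariant Cantor manifolds of quasi-periodic oscillations for a nonlinear Schr\"odinger equation}, Ann. of Math. 143 (1996).
\bibitem[LX23]{LX23} J. Liu, D. Xiang, \emph{Exact global control of small divisors in rational normal form}, arXiv:2307.12652.
\bibitem[OS20]{OS20} S. Oh, A. Stefanov, \emph{Smoothing and growth bound of periodic generalized Korteweg--de Vries equation}, arXiv:2001.08984.
\bibitem[P\"os02]{Pos02} J. P\"oschel, \emph{On the construction of almost periodic solutions for a nonlinear Schr\"odinger equation}, Ergodic Theory Dynam. Systems 22 (2002).
\bibitem[TL26]{TL26} Z. Tong, Y. Li, \emph{Nonpersistence of full-dimensional tori with polynomial decay in nonlinear Schr\"odinger equations}, arXiv:2610.22072.
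\bibitem[WY26]{WY26} Y. Wu, X. Yuan, \emph{Infinite-dimensional invariant tori for the perturbed modified KdV equation}, arXiv:2611.24652.
\end{thebibliography}
\end{document}
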